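\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Navier--Stokes equations with singular density, non-uniqueness]
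{Non-uniqueness of Leray--Hopf solutions of the unforced planar Navier--Stokes equations with singular density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the inhomogeneous incompressible Navier--Stokes equations in two dimensions, with constant viscosity and no external force. Leray--Hopf solutions are known to be unique if the density is bounded and bounded away from zero. We prove that the upper bound cannot be replaced by any finite Lebesgue norm. For every $p<\infty$ there are finite-energy data with $1\le\rho_0\in L^p$, smooth except at one point, from which a continuum of solutions emanates. These solutions satisfy the energy equality and are strong for positive times. The proof treats the density as a heat capacity in a Muckenhoupt class. The associated heat equation has a self-similar vortex that solves the nonlinear system exactly, and we show that this vortex is Rayleigh--Taylor unstable. A compactness argument in energy spaces that vary with the weight turns the instability into non-uniqueness.
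\end{abstract}
\maketitle

\section{Introduction}

\subsection{Problem setting and motivation}
Let $\Omega$ be a bounded domain in $\R^2$ with smooth boundary, or the flat torus $\T^2$. We consider the inhomogeneous incompressible Navier--Stokes equations
\begin{equation}\label{INS}
\left\{
\begin{aligned}
\rho_t+\dv(\rho u)=0,\qquad \dv u&=0 &&\text{in }\Omega\times(0,T),\\
(\rho u)_t+\dv(\rho u\otimes u)-\Delta u+\nabla\pi&=0 &&\text{in }\Omega\times(0,T),\\
u&=0 &&\text{on }\partial\Omega\times(0,T),\\
(\rho,u)(\cdot,0)&=(\rho_0,u_0) &&\text{in }\Omega,
\end{aligned}\right.
\end{equation}
for the density $\rho\ge0$, the velocity $u$ and the pressure $\pi$. The boundary condition is absent on the torus. Smooth solutions satisfy the energy equality
\begin{equation}\label{energy}
\frac12\int_\Omega\rho|u|^2(x,t)\,dx+\int_0^t\!\!\int_\Omega|\nabla u|^2\,dx\,dt'
=\frac12\int_\Omega\rho_0|u_0|^2\,dx,
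\end{equation}
and they conserve every Lebesgue norm of the density.

Lions \cite{Lions} asked whether finite-energy weak solutions of \eqref{INS} are unique in two dimensions, as they are for constant density. The answer is affirmative when $\rho_0$ is bounded and bounded away from zero \cite{HSWZ,Wang}. Whether uniqueness survives when the density is only in $L^p$ with $p$ large, or when the energy inequality is imposed on solutions with unbounded density, is recorded as open in \cite{Li}.

Linear theory gives some reason to expect a positive answer. The density enters the momentum equation in the same way as the heat capacity $\beta$ enters
\begin{equation}\label{heat}
\beta(x)u_t-\Delta u=0.
\end{equation}
Fang and Phan \cite{FP} proved that such equations are well posed in Sobolev spaces for a class of Muckenhoupt weights that contains $|x|^{-a}$ for small $a>0$. The purpose of this paper is to show that the nonlinear problem \eqref{INS} nevertheless loses uniqueness for densities of exactly this form, however small $a$ is.

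\subsection{Main results}
Let $\cV$ be the space of divergence-free vector fields in $H^1_0(\Omega)$, or in $H^1(\T^2)$. We write $x^\perp=(-x_2,x_1)$. A pair $(\rho,u)$ with
\[
0\le\rho\in C([0,T],L^1),\qquad u\in L^2((0,T),\cV),\qquad \sqrt\rho\,u\in L^\infty((0,T),L^2)
\]
is a \emph{Leray--Hopf solution} of \eqref{INS} if \eqref{energy} holds with ``$\le$'' for a.e.\ $t$, and
\begin{align*}
&\int_0^T\!\!\int_\Omega\rho(\psi_t+u\cdot\nabla\psi)\,dxdt+\int_\Omega\rho_0\psi(\cdot,0)\,dx=0,\\
&\int_0^T\!\!\int_\Omega\big[\rho u\cdot(\varphi_t+u\cdot\nabla\varphi)-\nabla u:\nabla\varphi\big]dxdt
+\int_\Omega\rho_0u_0\cdot\varphi(\cdot,0)\,dx=0
\end{align*}
for all functions $\psi$ and all divergence-free fields $\varphi$ in $C_0^\infty(\Omega\times[0,T))$. Our main result reads as follows.

\begin{theorem}\label{main}
Let $a\in(0,1)$, and let $B$ be a disc with center $x_0$ that is compactly contained in $\Omega$. Then there are $T>0$ and data $(\rho_0,u_0)$ with the following properties.
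\begin{enumerate}[leftmargin=*]
\item[\textup{(i)}] The data are smooth away from $x_0$ and equal $(1,0)$ outside $B$. Moreover $\rho_0\ge1$, $\dv u_0=0$, and for some $c_1,c_2>0$,
\[
\rho_0=c_1|x-x_0|^{-a},\qquad u_0=c_2|x-x_0|^{a-2}(x-x_0)^\perp\qquad\text{near }x_0.
\]
In particular, $\sqrt{\rho_0}\,u_0\in L^2(\Omega)$.
\item[\textup{(ii)}] Problem \eqref{INS} has a family $\{(\rho^\alpha,u^\alpha)\}_{\alpha\in[1/2,1]}$ of pairwise distinct Leray--Hopf solutions.
\item[\textup{(iii)}] Each of them satisfies the energy equality \eqref{energy} for all $t\in[0,T]$, and $\rho(\cdot,t)$ is equimeasurable with $\rho_0$. For all $p<2/a$ and $\tau\in(0,T)$,
\begin{gather*}
\rho\in C([0,T],L^p),\qquad \sqrt\rho\,u\in C([0,T],L^2),\\
u\in L^\infty((\tau,T),H^1),\qquad \sqrt\rho\,u_t\in L^2(\Omega\times(\tau,T)).
\end{gather*}
\end{enumerate}
\end{theorem}

Since $a$ is arbitrary, every finite Lebesgue exponent is covered.

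\begin{corollary}\label{cor}
Let $p\in[2,\infty)$, $s\in[0,2/p)$ and $\epsilon>0$. There are finite-energy data with
\[
\rho_0\ge1,\qquad \|\rho_0-1\|_{L^p}<\epsilon,\qquad u_0\in H^s,
\]
for which \eqref{INS} has a continuum of Leray--Hopf solutions satisfying \eqref{energy} on some interval $[0,T]$. The same is true on $\T^n$ for every $n\ge2$.
\end{corollary}

Thus $p=\infty$ is the only exponent for which the hypothesis $1\le\rho_0\in L^p$ ensures uniqueness for all finite-energy data.

\subsection{Literature review and state of the art}
Global weak solutions of \eqref{INS} with bounded density were constructed by Kazhikhov \cite{Ka}, Simon \cite{Si} and Lions \cite{Lions}. In two dimensions, Danchin and Mucha \cite{DM} obtained unique global solutions for bounded density and $u_0\in H^1$. For $u_0\in L^2$ and density bounded above and away from zero, uniqueness was proved by Hao, Shao, Wei and Zhang \cite{HSWZ} in the plane, and by Wang \cite{Wang} in bounded domains. Violini \cite{Vi} treated Lipschitz density patches surrounded by vacuum.

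Less is known for unbounded densities. Adogbo, Mucha and Szlenk \cite{AMS} constructed unique global solutions for densities in a subclass of the Yudovich class, which excludes power singularities. In the opposite direction, Li \cite{Li} constructed infinitely many weak solutions with the same smooth initial data and with density in $C_tL^p$, for $p$ close to $1$. This is the closest earlier result, and it reaches neither large $p$ nor the energy inequality. Theorem \ref{main} reaches both at once. Unlike those in \cite{Li}, our data are singular at one point.

The idea that an unstable self-similar solution causes non-uniqueness is due to Jia and \v Sver\'ak \cite{JS}. It was carried out by Vishik \cite{Vishik} for the forced Euler equations, and by Albritton, Bru\'e and Colombo \cite{ABC,ABC2} for the forced Navier--Stokes equations in three dimensions. In those works the force makes it possible to choose the unstable profile. Hou, Wang and Yang \cite{HWY} announced a computer-assisted proof for the unforced homogeneous equations in three dimensions. Our result is two-dimensional, and it uses neither a force nor computer assistance.

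That a vortex with a heavy core can be Rayleigh--Taylor unstable is well known in fluid mechanics \cite{JFC,SFMJ}. The search for localized modes with large angular frequency goes back to Leibovich and Stewartson \cite{LS}; see \cite{AO} for a rigorous treatment of inviscid vortex columns. We need an eigenvalue for a specific viscous vortex in similarity variables, and we prove its existence from scratch.

\subsection{Main difficulties and our approach}
We use two ideas from \cite{FP} and the earlier papers of Cho, Fang and Phan cited there. The first is to measure time by the weight: in the plane, the parabolic cylinder over a disc has height proportional to the mass of that disc. For $\beta=|x|^{-a}$ this gives a scaling of \eqref{INS} for which the energy is supercritical. A circular flow with density $\beta$ solves \eqref{INS} as soon as it solves \eqref{heat}. We therefore obtain explicit unforced self-similar vortices with locally finite energy and arbitrary amplitude $A$.

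The first difficulty is that the profile of this vortex is dictated by the equation. Also, the buoyancy term does not decay at the origin, so it is not a compact perturbation of the inviscid transport operator. We let $A$ and the angular frequency $m$ tend to infinity together, with $A\sim m^7$. The mode is then confined by viscosity from the inside and by differential rotation from the outside. The limit is a one-dimensional Schr\"odinger operator with a complex potential, which has an eigenvalue by Lidskii's theorem.

The second difficulty is the passage to the nonlinear problem. The perturbed density $\rho$ need not be comparable with $\beta$, so the nonlinear and the linearized problems have different energy spaces. Here we use the second idea, from \cite[Lemma 4.6 and Proposition 4.7]{FP}. One argues by contradiction along a sequence of weights, obtains compactness from weighted moments, and compares the energy identities of the sequence with those of its limit. In our setting some energy may be lost in the limit. We show that the loss is bounded by an absolute constant, however long the time interval. The unstable mode outgrows this error, and an invariant cone argument of the classical kind \cite{Henry} finishes the proof.

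\subsection{Organization of the paper}
Section \ref{sec-vortex} introduces the scaling and the vortex. Section \ref{sec-compact} contains the equations for perturbations and the compactness result. Linear instability is proved in Section \ref{sec-linear}, and Theorem \ref{main} in Section \ref{sec-proof}. Corollary \ref{cor} is deduced in Section \ref{sec-end}.

\section{Weighted scaling and a self-similar vortex}\label{sec-vortex}

\subsection{The weighted scaling}
From now on we fix $a\in(0,1)$ and set
\[
\beta(x)=|x|^{-a},\qquad b=2-a\in(1,2),\qquad \kappa=2/b\in(1,2).
\]
We use polar coordinates $(r,\theta)$ with unit vectors $e_r,e_\theta$, and $\|\cdot\|$ is the unweighted $L^2$ norm. The letters $N$ and $c$ stand for positive constants that may change from line to line.

The weighted cylinder of \cite{FP} over $B_\ell=B_\ell(0)$ has height $\pi^{-1}\int_{B_\ell}\beta\,dx=\kappa\ell^b$. Accordingly, the dilation
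\begin{equation}\label{scaling}
(\rho,u)\longmapsto\big(\ell^a\rho(\ell x,\ell^bt),\ \ell^{b-1}u(\ell x,\ell^bt)\big)
\end{equation}
preserves the differential equations in \eqref{INS} and fixes the density $\beta$. It multiplies the kinetic energy by $\ell^{-a}$.

\subsection{The vortex and its localization}
For $y\ge0$ let
\[
f(y)=\kappa\int_0^1e^{-ys}(1-s)^{\kappa-1}ds,\qquad g(y)=f(y)+yf'(y).
\]

\begin{lemma}\label{f-lemma}
The function $f$ solves $yf''+(1+\kappa+y)f'+f=0$, with $f(0)=1$ and $f'(0)=-1/(1+\kappa)$. Moreover,
\[
0<f\le\min\{1,\kappa/y\},\qquad 0\le-yf'\le\min\{f,1-f\},\qquad |y^2f''|\le1.
\]
\end{lemma}

\begin{proof}
The left side of the equation equals $\kappa\int_0^1\frac{d}{ds}[e^{-ys}s(1-s)^\kappa]\,ds=0$. The values at $0$ and the bound on $y^2f''$ follow from the definition. Since $f$ is positive, decreasing and convex, $0\le-yf'\le1-f$. Finally,
\[
yf(y)=\kappa\int_0^ye^{-s}(1-s/y)^{\kappa-1}ds
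\]
increases to $\kappa$. Hence $f\le\kappa/y$ and $-yf'\le f$.
\end{proof}

Given $A>0$, we define
\begin{equation}\label{U-def}
U(x,t)=\frac At f(y)\,x^\perp,\qquad y=\frac{|x|^b}{b^2t}.
\end{equation}
This field is invariant under \eqref{scaling}. It is $C^2$ in $x$ for $t>0$, because $b>1$. For $x\neq0$ it tends to $2Ab|x|^{-b}x^\perp$ as $t\to0$. Using $\Delta(\omega(r)x^\perp)=(\omega''+3\omega'/r)x^\perp$ and Lemma \ref{f-lemma}, we find $\beta U_t=\Delta U$. The field $\beta U\cdot\nabla U$ is radial, hence a gradient, so $(\beta,U)$ solves the equations in \eqref{INS} in the plane. We also record that
\begin{equation}\label{W-def}
W:=\frac{U_t+U\cdot\nabla U}{|x|}=-\frac1{t^2}\big(A^2f(y)^2e_r+Ag(y)e_\theta\big).
\end{equation}

\begin{lemma}\label{local}
There is a field $\bar U=\bar\omega(|x|,t)x^\perp$, smooth on $(\R^2\setminus\{0\})\times[0,1]$, equal to $U$ in $B_{1/8}$ and to $0$ outside $B_{1/2}$, with the following properties. The error $F=\beta\bar U_t-\Delta\bar U$ satisfies $\|F(\cdot,t)\|_{L^\infty}=O(t^j)$ for every $j$. With $\bar W=(\bar U_t+\bar U\cdot\nabla\bar U)/|x|$,
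\begin{equation}\label{U-bound}
\frac{|\bar U|}{|x|}+|\nabla\bar U|+t|\bar W|\le\frac{N}{t+|x|^b},\qquad N=N(a,A).
\end{equation}
\end{lemma}

\begin{proof}
We first check that $\omega=Af(y)/t$ is smooth up to $t=0$ for $r>0$. Split the integral defining $f$ by a smooth partition of unity. The part supported in $s\ge1/3$ vanishes to infinite order at $t=0$. After the substitution $s=t\varsigma$, the other part has the form $\int_0^\infty e^{-\varsigma r^b/b^2}\psi(t\varsigma)\,d\varsigma$ with $\psi\in C_0^\infty([0,\infty))$, which is smooth.

Let $\chi(r)$ be a smooth cutoff, equal to $1$ for $r\le1/4$ and to $0$ for $r\ge1/3$. Put $\mathcal L=r^a(\partial_r^2+3r^{-1}\partial_r)$. Then $R=(\partial_t-\mathcal L)(\chi\omega)$ is smooth up to $t=0$ and supported in $1/4\le r\le1/3$. By Borel's lemma there is a smooth $\omega_1$, supported in $1/8<r<1/2$, such that at $t=0$
\[
\omega_1=0,\qquad \partial_t^{j+1}\omega_1=\mathcal L\partial_t^j\omega_1-\partial_t^jR\quad(j\ge0).
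\]
For $\bar\omega=\chi\omega+\omega_1$, the error $F$ vanishes to infinite order at $t=0$. Estimate \eqref{U-bound} follows from Lemma \ref{f-lemma} in $B_{1/8}$, and from smoothness elsewhere.
\end{proof}

\section{Strong solutions, the linearized problem, and a compactness result}\label{sec-compact}

\subsection{Strong solutions and their energy identities}
After a translation and the usual parabolic dilation, which does not change the values of the density, we may assume that $B=B_2(0)$ in Theorem \ref{main}. A torus is identified with a square centered at $0$. Fix a radially nondecreasing function $\bar r$, smooth away from $0$, with
\[
\bar r=|x|\ \text{ in }B_{1/2},\qquad \bar r=1\ \text{ outside }B_2,\qquad |\nabla\bar r|\le1.
\]
Our data are
\begin{equation}\label{data}
\rho_0=\bar r^{-a},\qquad u_0=\bar U(\cdot,0),
\end{equation}
with $A$ to be chosen later. They satisfy Theorem \ref{main}(i). We look for solutions of the form
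\begin{equation}\label{ansatz}
u=\bar U+v,\qquad \rho=\zeta^{-a},\qquad \zeta_t+u\cdot\nabla\zeta=0,
\end{equation}
and we set $\eta=\bar r-\zeta$. Near the origin, $\eta$ is the radial displacement of the fluid. Observe that
\begin{equation}\label{Gamma}
\rho-\rho_0=\rho\,\Gamma(\zeta/\bar r)\,\frac{\eta}{\bar r},\qquad\text{where}\quad
\Gamma(s)=\frac{1-s^a}{1-s}\in(0,1],\quad \Gamma(1)=a.
\end{equation}
Since $\rho_0\bar U\cdot\nabla\bar U$ is a gradient, the momentum equation for $u$ becomes
\begin{equation}\label{v-eqn}
\int_\Omega\big[\rho(v_t+u\cdot\nabla v+G)\cdot w+\nabla v:\nabla w\big]dx=0\qquad\text{for all }w\in\cV,
\end{equation}
where $\rho G=\rho v\cdot\nabla\bar U+(\rho-\rho_0)|x|\bar W+F$, that is,
\begin{equation}\label{G-def}
G=v\cdot\nabla\bar U+\Gamma(\zeta/\bar r)\,\eta\bar W+F/\rho .
\end{equation}

We use the following results of DiPerna and Lions; see \cite{DL} and \cite[Chapter 2]{Lions}. Let $I$ be a compact interval and $u\in L^2(I,\cV)$. For each bounded initial datum, the transport equation in \eqref{ansatz} has a unique bounded weak solution. It belongs to $C(I,L^1)$, continuous functions of it are again solutions, and its distribution function does not depend on time. If a sequence of velocities is bounded in $L^2(I,\cV)$ and converges in $L^2(\Omega\times I)$, and the data converge uniformly, then the solutions converge in $C(I,L^1)$.

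\begin{definition}\label{strong}
Let $I\subset(0,1]$ be a compact interval. A \emph{strong solution} on $I$ is a pair $(\zeta,v)$ with $v\in L^\infty(I,\cV)\cap H^1(I,L^2)$, such that \eqref{ansatz} holds, \eqref{v-eqn} holds for a.e.\ $t\in I$, and $\zeta(\cdot,t)$ is equimeasurable with a function lying between $\bar r/2$ and $2\bar r$.
\end{definition}

The last condition gives $0<\zeta\le2$ a.e.\ and
\begin{equation}\label{tail}
|\{\zeta(\cdot,t)<s\}|\le N(\Omega)s^2\qquad\text{for all }s>0.
\end{equation}
Hence $\rho\ge1/2$, and $\rho(\cdot,t)$ is bounded in $L^p$ for each $p<2/a$. Note that $2/a>2$. The truncations $\min\{\zeta^{-a},M\}$ are bounded Lipschitz functions of $\zeta$. Therefore, on a set of finite measure and among functions satisfying \eqref{tail},
\begin{equation}\label{zeta-rho}
\zeta\mapsto\zeta^{-a}\ \text{ is uniformly continuous from $L^1$ to $L^p$, for }p<2/a.
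\end{equation}
In particular $\rho\in C(I,L^p)$. By interpolation, $v\in C(I,L^l)$ for all $l<\infty$.

The following identities will be used for both the nonlinear and the linearized problem. The test functions $\psi$ and $\varphi$ are smooth, compactly supported and independent of $t$, and $\dv\varphi=0$:
\begin{align}
\frac d{dt}\int\rho v\cdot\varphi&=\int\big[\rho v\cdot(u\cdot\nabla\varphi)-\nabla v:\nabla\varphi-\rho G\cdot\varphi\big],\label{I1}\\
\frac d{dt}\int\rho\eta\psi&=\int\big[\rho\eta\,u\cdot\nabla\psi+\rho(v\cdot e)\psi\big],\label{I2}\\
\frac12\frac d{dt}\int\rho|v|^2&=-\int|\nabla v|^2-\int\rho G\cdot v,\label{I3}\\
\frac12\frac d{dt}\int\rho\eta^2&=\int\rho\eta\,v\cdot e.\label{I4}
\end{align}
It is understood that the differentiated quantities are absolutely continuous in $t$.

\begin{lemma}\label{identities}
A strong solution satisfies \eqref{I1}--\eqref{I4} with $e=\nabla\bar r$. In addition, $(\rho,u)$ solves the differential equations in \eqref{INS} weakly, and $\frac12\frac d{dt}\int\rho|u|^2=-\int|\nabla u|^2$.
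\end{lemma}

\begin{proof}
By truncation, each $\varrho\in\{\rho,\rho\zeta,\rho\zeta^2\}$ solves the continuity equation. Both $\varrho$ and $\varrho u$ lie in $L^\infty(I,L^p)$ for some $p>2$. So the formula
\[
\frac d{dt}\int\varrho\Phi=\int\varrho(\Phi_t+u\cdot\nabla\Phi)
\]
extends by density to all $\Phi\in W^{1,p'}(\Omega\times I)$. Since $p'<2$, we may take $\varrho=\rho$ and $\Phi=v\cdot\varphi$ or $|v|^2$. Together with \eqref{v-eqn}, this gives \eqref{I1} and \eqref{I3}. The assertions on $u$ follow in the same way. To obtain \eqref{I2} and \eqref{I4}, expand $\eta=\bar r-\zeta$ and use $\bar U\cdot\nabla\bar r=0$.
\end{proof}

To compare perturbations with different weights, we place them in the single space $\bL=L^2(\R^2,\R^3)$. The \emph{state} of a triple $(\rho,v,\eta)$ at time $t$ is
\begin{equation}\label{state}
Z(t)(x)=t^{1/b}\big(\sqrt\rho\,v,\ t^{-1}\sqrt\rho\,\eta\big)(t^{1/b}x,t),
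\end{equation}
extended by zero outside the domain. Thus $\|Z(t)\|^2=\int\rho(|v|^2+t^{-2}\eta^2)\,dx$.

\subsection{The linearized problem}
Let $\cH_\beta$ be the space of divergence-free fields in $L^2(\beta)=L^2(\R^2,\beta\,dx)$, and let $\cV_\beta=\{v\in\cH_\beta:\nabla v\in L^2\}$. The linearization at $(\beta,U)$ is
\begin{equation}\label{lin}
\left\{
\begin{aligned}
\beta\big(v_t+U\cdot\nabla v+v\cdot\nabla U+a\eta W\big)-\Delta v+\nabla\pi&=0,\qquad \dv v=0,\\
\eta_t+U\cdot\nabla\eta&=v\cdot e_r.
\end{aligned}\right.
\end{equation}
Let $\Lambda>1$ and $I=[1,\Lambda]$. A solution on $I$ is a pair $v\in L^\infty(I,\cH_\beta)\cap L^2(I,\cV_\beta)$, $\eta\in L^\infty(I,L^2(\beta))$ that satisfies \eqref{I1} and \eqref{I2} with
\[
(\rho,u,G,e)=(\beta,\ U,\ v\cdot\nabla U+a\eta W,\ e_r).
\]

\begin{lemma}\label{lin-wp}
Smooth compactly supported divergence-free fields are dense in $\cH_\beta$ and in $\cV_\beta$. For each datum in $\cH_\beta\times L^2(\beta)$ at $t=1$, problem \eqref{lin} has a unique solution on $I$. It is continuous in time with values in this space, depends boundedly on the datum, and satisfies \eqref{I3} and \eqref{I4}.
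\end{lemma}

\begin{proof}
Write $v=\nabla^\perp\Psi$. Let $\Psi_R$ be the mean of $\Psi$ on $B_{2R}\setminus B_R$, and let $\chi_R$ be a standard cutoff for this annulus. There $\beta$ is comparable with $R^{-a}$. Poincar\'e's inequality on the annulus shows that $\nabla^\perp(\chi_R(\Psi-\Psi_R))\to v$ in the respective norm as $R\to\infty$. Mollification also converges, because $\beta$ is an $A_2$ weight.

The flow of $U$ rotates each circle $|x|=r$, so it preserves $\beta\,dx$. Hence $\eta$ is given by integration along this flow. It satisfies \eqref{I4} and
\[
\|\sqrt\beta\eta(t)\|\le\|\sqrt\beta\eta(1)\|+\int_1^t\|\sqrt\beta v\|\,dt'.
\]
The coefficients $\sqrt\beta U$, $\nabla U$ and $W$ are bounded on $\R^2\times I$. Thus the equation for $v$ is an abstract parabolic equation in the triple $\cV_\beta\subset\cH_\beta\subset\cV_\beta^*$, with a bounded Volterra term. The variational theory \cite[Chapter 3]{LM} and Picard iteration give the remaining assertions. For \eqref{I3} we use $\dv(\beta U)=0$.
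\end{proof}

Let $\bL_0=\sqrt\beta\,(\cH_\beta\times L^2(\beta))$, a closed subspace of $\bL$. We define $S_\Lambda:\bL\to\bL_0$ as follows. Project orthogonally onto $\bL_0$, solve \eqref{lin} with this state at $t=1$, and take the state of $(\beta,v,\eta)$ at $t=\Lambda$. The map
\[
(v,\eta)\longmapsto(\tau^{1/2}v,\ \tau^{-1/2}\eta)(\tau^{1/b}x,\tau t)
\]
preserves \eqref{lin} and replaces $Z(t)$ by $Z(\tau t)$. Consequently $S_{\Lambda\Lambda'}=S_\Lambda S_{\Lambda'}$.

\subsection{A compactness lemma}
The next lemma is modeled on \cite[Lemma 4.6]{FP}. What matters is that the constant in its conclusion depends on neither $\Lambda$ nor $A$.

\begin{lemma}\label{compact}
Let $I=[1,\Lambda]$, and let $\Omega_k\subset\R^2$ be open sets such that every disc lies in $\Omega_k$ for all large $k$. Suppose that $\rho_k>0$, $u_k$, $v_k$, $\eta_k$, $e_k$ and
\[
G_k=M_kv_k+\eta_kW_k+F_k
\]
satisfy \eqref{I1}--\eqref{I4} in $\Omega_k\times I$, with $\dv v_k(t)=0$ for all $t\in I$. Assume also the following.
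\begin{enumerate}[leftmargin=*]
\item[\textup{(i)}] For every disc $B$, uniformly in $t\in I$, we have $\rho_k\to\beta$ in $L^2(B)$, $\rho_k^{-1}\to\beta^{-1}$ in $L^1(B)$, $\sqrt{\rho_k}u_k\to\sqrt\beta U$ in $L^2(B)$, and $\sqrt{\rho_k}F_k\to0$ in $L^2(\Omega_k)$.
\item[\textup{(ii)}] We have $|M_k|+|W_k|\le N(1+|x|)^{-b}$ and $|e_k|\le1$. For each $t$, $(M_k,W_k,e_k)$ converges to $(\nabla U,aW,e_r)$ locally in measure.
\item[\textup{(iii)}] The states $Z_k$ of $(\rho_k,v_k,\eta_k)$ satisfy $\|Z_k(1)\|\le1$ and $Z_k(1)\rightharpoonup Z_\infty$ in $\bL$.
\end{enumerate}
Then $\limsup_{k\to\infty}\|Z_k(\Lambda)-S_\Lambda Z_\infty\|\le\sqrt2$.
\end{lemma}

\begin{proof}
We may pass to subsequences. From \eqref{I3}, \eqref{I4} and Gr\"onwall's inequality,
\begin{equation}\label{k-bound}
\sup_{t\in I}\int\rho_k(|v_k|^2+\eta_k^2)\,dx+\int_I\int|\nabla v_k|^2dxdt\le N.
\end{equation}
Since $\|v_k\|_{L^1(B)}\le\|\rho_k^{-1}\|_{L^1(B)}^{1/2}\|\sqrt{\rho_k}v_k\|$, the sequence $v_k$ is bounded in $L^\infty(I,L^1(B))$ and in $L^2(I,H^1(B))$ for every disc $B$.

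\emph{Step 1: convergence at each time.}
By \eqref{I1}, \eqref{I2} and \eqref{k-bound}, the moments $\int\rho_kv_k\cdot\varphi$ and $\int\rho_k\eta_k\psi$ are bounded in $H^1(I)$. By a diagonal argument and density, they converge uniformly on $I$ for all $\varphi$ and $\psi$.

Fix $t\in I$, and let $\sqrt\beta(v,\eta)$ be a weak limit point of $\sqrt{\rho_k}(v_k,\eta_k)(t)$. By (i), $\rho_k^{\pm1/2}\to\beta^{\pm1/2}$ in $L^2(B)$. Hence $v$ is a distributional limit point of $v_k(t)$, so $v\in\cH_\beta$. Also, the moments of $(v,\eta)$ are the limits of the moments above. By the density assertion in Lemma \ref{lin-wp}, the limit point is unique. Thus
\begin{equation}\label{weak-t}
\sqrt{\rho_k}(v_k,\eta_k)(t)\rightharpoonup\sqrt\beta(v,\eta)(t)\quad\text{in }\bL,\qquad\text{for every }t\in I.
\end{equation}

The embedding $L^1(B)\subset H^{-2}(B)$ is compact, so $v_k(t)\to v(t)$ in $H^{-2}(B)$. By dominated convergence, $v_k\to v$ in $L^2(I,H^{-2}(B))$. Ehrling's inequality
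\[
\|w\|_{L^4(B)}\le\epsilon\|w\|_{H^1(B)}+N_\epsilon\|w\|_{H^{-2}(B)}
\]
upgrades this to convergence in $L^2(I,L^4(B))$. Using (i) again, we get
\begin{equation}\label{strong-loc}
\sqrt{\rho_k}v_k\to\sqrt\beta v\quad\text{in }L^2(B\times I).
\end{equation}

\emph{Step 2: the limit equation.}
Let $G=v\cdot\nabla U+a\eta W$. By (i), (ii) and \eqref{weak-t}, $\sqrt{\rho_k}G_k\rightharpoonup\sqrt\beta G$ in $L^2(\R^2\times I)$. Also $\nabla v_k\rightharpoonup\nabla v$ in this space. Each term in \eqref{I1} and \eqref{I2} now pairs a weakly convergent factor with a strongly convergent one. So $(v,\eta)$ solves \eqref{lin}, with state $Z_\infty$ at time $1$ and state $S_\Lambda Z_\infty$ at time $\Lambda$.

\emph{Step 3: comparison of the energy identities.}
By (i), (ii) and \eqref{k-bound}, the $L^2$ norm of $\sqrt{\rho_k}G_k$ on $\{|x|>R\}\times I$ is at most $NR^{-b}+o(1)$. Together with \eqref{strong-loc}, this shows that
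\[
\int_1^t\!\!\int\rho_kG_k\cdot v_k\longrightarrow\int_1^t\!\!\int\beta G\cdot v.
\]
Integrate \eqref{I3} for $v_k$ and for $v$, and subtract. By lower semicontinuity of the dissipation and \eqref{weak-t},
\begin{equation}\label{defect-v}
\limsup_{k\to\infty}\|\sqrt{\rho_k}v_k(t)-\sqrt\beta v(t)\|^2
=\limsup_{k\to\infty}\|\sqrt{\rho_k}v_k(t)\|^2-\|\sqrt\beta v(t)\|^2\le1.
\end{equation}
By (ii), also $\limsup_k\|\sqrt{\rho_k}v_k\cdot e_k-\sqrt\beta v\cdot e_r\|\le1$ at each time.

Put $d(t)=\limsup_k\|\sqrt{\rho_k}\eta_k(t)-\sqrt\beta\eta(t)\|$. For weakly convergent sequences in a Hilbert space,
\[
(\xi_k,\omega_k)-(\xi,\omega)=(\xi_k-\xi,\omega_k-\omega)+o(1).
\]
Subtracting the integrated identities \eqref{I4} and applying Fatou's lemma, we therefore obtain $d(t)^2\le1+2\int_1^td(t')\,dt'$. This implies $d(t)\le t$. In view of \eqref{state} and \eqref{defect-v},
\[
\limsup_{k\to\infty}\|Z_k(\Lambda)-S_\Lambda Z_\infty\|^2\le1+\Lambda^{-2}d(\Lambda)^2\le2.\qedhere
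\]
\end{proof}

\begin{corollary}\label{quasi}
If $Y_k\rightharpoonup0$ in $\bL$, then $\limsup_k\|S_\Lambda Y_k\|\le\sqrt2\limsup_k\|Y_k\|$. Outside the closed unit disc, the spectrum of $S_2$ consists of isolated eigenvalues of finite algebraic multiplicity.
\end{corollary}

\begin{proof}
The first assertion is Lemma \ref{compact} applied to solutions of \eqref{lin}. It implies that the essential norm of $S_2^j=S_{2^j}$ is at most $\sqrt2$ for all $j$. So the essential spectral radius of $S_2$ is at most $1$.
\end{proof}

\section{Linear instability of the vortex}\label{sec-linear}
This section is devoted to the following result.

\begin{proposition}\label{instability}
For every $K>0$ there is $A=A(a,K)>0$ such that $S_2$ has a complex eigenvalue of modulus greater than $2^K$.
\end{proposition}

In this section, functions are complex valued, and the constants $N$ and $c$ depend only on $a$.

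\subsection{Reduction to a problem on the line}
Let $m\ge2$ be an integer. We choose the amplitude $A$ and a variable $z\in\R$ by
\[
A=\frac{m^7}{b^2(1+\kappa)},\qquad \frac{r^b}{b^2}=(1+\kappa)m^{-3}e^{bz}.
\]
Then $\partial_z=r\partial_r$ and $A^{-1}r^{-b}=m^{-4}e^{-bz}$. We evaluate $f$, $g$ and $h=1-f$ at $y=r^b/b^2$, and regard them as functions of $z$. From here to the end of the section, a prime denotes $\partial_z$, and $(\phi,\chi)=\int_\R\phi\bar\chi\,dz$. Since $\min\{f,h\}\le2fh$, Lemma \ref{f-lemma} gives
\begin{equation}\label{f-z}
|f'|\le4fh,\qquad |f''|\le N,\qquad 0\le g\le1,\qquad f\le m^{3/2}e^{-bz/2}.
\end{equation}
Moreover, $h$ is increasing, and $m^3h\to e^{bz}$ locally uniformly as $m\to\infty$.

Put $P=\partial_z+a/2$ and $L=P^2-m^2$. We seek a solution of \eqref{lin} of the form
\begin{equation}\label{mode}
v=t^{\lambda-1/2}V(t^{-1/b}x),\qquad \eta=t^{\lambda+1/2}\Xi(t^{-1/b}x),\qquad \lambda=A(\mu-im)-1,
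\end{equation}
with $\Re\mu>0$ and
\[
V=\nabla^\perp\big(r^{a/2}\phi(z)e^{im\theta}\big)=r^{-b/2}\big(-im\phi\,e_r+P\phi\,e_\theta\big)e^{im\theta},
\qquad \Xi=r^{-b/2}\xi(z)e^{im\theta}.
\]
Its state is $Z(t)=t^\lambda\sqrt\beta(V,\Xi)$. Define
\[
\vartheta=\mu-imh,\qquad \cT=\vartheta-(Ab)^{-1}\partial_z.
\]
The operator $\cT-\mu$ is skew-adjoint on $L^2(\R)$, so $\|\cT^{-1}\|\le1/\Re\mu$.

By self-similarity it is enough to verify \eqref{lin} at $t=1$. The second equation reads $A\cT\xi=-im\phi$, so we set $\xi=-imA^{-1}\cT^{-1}\phi$. For the first equation we use \eqref{W-def} and
\begin{gather*}
U\cdot\nabla V+V\cdot\nabla U=A\big(imfV+2fV^\perp+f'(V\cdot e_r)e_\theta\big),\\
\operatorname{curl}V=r^{a/2-2}L\phi\,e^{im\theta},\qquad \beta r^{-b}\,r\,dr=dz.
\end{gather*}
Test the equation with the conjugate of $\nabla^\perp(r^{a/2}\chi e^{im\theta})$, and divide by $2\pi A$. The term $2fV^\perp$ contributes
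\[
-2im\int f\big(\phi\overline{P\chi}+P\phi\,\bar\chi\big)dz=-2im\big((af-f')\phi,\chi\big).
\]
The equation therefore becomes $\cB(\phi,\chi)=0$, where
\begin{equation}\label{B-def}
\begin{aligned}
\cB(\phi,\chi)={}&m^2\big((\cT-A^{-1})\phi,\chi\big)+\big((\cT-A^{-1})P\phi,P\chi\big)\\
&-2im\big((af-f')\phi,\chi\big)-im(f'\phi,P\chi)+m^{-4}(e^{-bz}L\phi,L\chi)\\
&-am^2(f^2\cT^{-1}\phi,\chi)+iamA^{-1}(g\cT^{-1}\phi,P\chi).
\end{aligned}
\end{equation}
In the second term, the derivative in $\cT$ is moved onto $P\chi$. We work in the Hilbert space
\[
X=\{\chi\in H^2(\R):e^{-bz/2}\chi\in H^2(\R)\}.
\]

\begin{lemma}\label{reduction}
Suppose that $0\ne\phi\in H^1(\R)$, that $e^{-bz/2}\phi\in H^2(\R)$, and that $\cB(\phi,\chi)=0$ for all $\chi\in X$. Then $2^\lambda$ is an eigenvalue of $S_2$.
\end{lemma}

\begin{proof}
The assumptions give $V,\Xi\in L^2(\beta)$ and $\nabla V,\,V/r\in L^2(\R^2\setminus\{0\})$. So the origin is removable, and $V\in\cV_\beta$.

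A test field in \eqref{I1} has the form $\nabla^\perp\bar\Psi$ with $\Psi\in C_0^\infty(\R^2)$. Only the angular Fourier mode $\Psi_m(r)e^{im\theta}$ of $\Psi$ contributes. The function $\Psi_m$ and its $z$-derivatives are $O(r^m)$, so $\chi=r^{-a/2}\Psi_m\in X$. Hence \eqref{I1} holds. Identity \eqref{I2} follows in the same way from $A\cT\xi=-im\phi$. Thus \eqref{mode} is a solution in the class of Lemma \ref{lin-wp}, and $Z(2)=2^\lambda Z(1)\neq0$.
\end{proof}

\subsection{The limiting operator}
Let $X_\infty$ be the space of $\phi\in H^1(\R)$ with $\int\cosh(bz)|\phi|^2dz<\infty$. On this space consider
\[
\mathfrak h(\phi,\chi)=\sqrt a\,(P\phi,P\chi)+\big((e^{-bz}-2ie^{bz})\phi,\chi\big).
\]
Since $\|P\phi\|^2=\|\phi'\|^2+\frac{a^2}4\|\phi\|^2$, the form $(1+i)\mathfrak h$ is bounded and coercive on $X_\infty$. Let $H$ be the operator in $L^2(\R)$ associated with $\mathfrak h$.

\begin{lemma}\label{Lidskii}
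The spectrum of $H$ is discrete and nonempty.
\end{lemma}

\begin{proof}
Let $H_0=-\partial_z^2+\cosh(bz)$. By Neumann bracketing, $H_0$ has $O(\sqrt E\log E)$ eigenvalues below $E$. So $H_0^{-1/2}$ is Hilbert--Schmidt. By coercivity, $H^{-1}=H_0^{-1/2}CH_0^{-1/2}$ with $C$ bounded, and hence $H^{-1}$ is of trace class. For $\psi\ne0$ and $\phi=H^{-1}\psi$ we have $\Re(H^{-1}\psi,\psi)=\Re\mathfrak h(\phi,\phi)>0$. So the trace of $H^{-1}$ is not zero. By Lidskii's theorem \cite[Chapter 3]{BS}, the trace is the sum of the eigenvalues. Therefore $H^{-1}$ has a nonzero eigenvalue.
\end{proof}

Fix an eigenvalue $E_0$ of $H$, and a closed disc $\bD\subset\mathbb C$ centered at $E_0$ with no eigenvalue on $\partial\bD$. For $E\in\bD$ and large $m$ we take
\[
\mu=\varsigma+\sqrt{a+\varsigma^2},\qquad \varsigma=\frac{ia}m-\frac E{2m^2}.
\]
Then $\mu$ is holomorphic in $E$, and
\begin{equation}\label{mu}
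\mu=\sqrt a+O(m^{-1}),\qquad m^2\mu-2iam-\frac{am^2}\mu=-E,\qquad |\vartheta|\ge c(1+mh).
\end{equation}
With this choice, \eqref{B-def} can be rewritten as
\begin{equation}\label{B-two}
\begin{aligned}
\cB(\phi,\chi)={}&(\vartheta P\phi,P\chi)+((q-E)\phi,\chi)+m^{-4}(e^{-bz}L\phi,L\chi)\\
&-im(f'\phi,P\chi)+(Ab)^{-1}\big(P\phi,(P\chi)'\big)+\mathcal R(\phi,\chi),
\end{aligned}
\end{equation}
where
\begin{align*}
q={}&m^2\Big(-imh+\frac a\mu-\frac{af^2}\vartheta\Big)+2im(ah+f'),\\
\mathcal R(\phi,\chi)={}&-m^2A^{-1}(\phi+b^{-1}\phi',\chi)-A^{-1}(P\phi,P\chi)\\
&-am^2\big(f^2(\cT^{-1}-\vartheta^{-1})\phi,\chi\big)+iamA^{-1}(g\cT^{-1}\phi,P\chi).
\end{align*}
We have $(\cT^{-1}-\vartheta^{-1})\phi=(Ab)^{-1}\cT^{-1}(\phi/\vartheta)'$. By \eqref{f-z} and \eqref{mu}, the function $1/\vartheta$ and its derivative are bounded uniformly in $m$. Hence
\begin{equation}\label{R}
|\mathcal R(\phi,\chi)|\le Nm^{-5}\|\phi\|_{H^1}\|\chi\|_{H^1}.
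\end{equation}

To estimate $q$, write $s=mh$. Then
\[
\frac a\mu-\frac{af^2}\vartheta=\frac{-ias}{\mu\vartheta}+\frac{a(1-f^2)}\vartheta
=\frac{-i\sqrt a\,s}{\sqrt a-is}+O\Big(\frac h{1+s}\Big).
\]
Since $h\le\min\{s,1\}$, it follows that
\begin{equation}\label{q}
q=m^2\Big(-is+\frac{\sqrt a\,s\,(s-i\sqrt a)}{a+s^2}\Big)+O\big(m\min\{s,1\}\big).
\end{equation}
Put $Q=m^2(fs+\min\{s,1\})$. As $m\to\infty$, locally uniformly in $z$ and uniformly in $E\in\bD$,
\begin{equation}\label{coef-conv}
\vartheta\to\sqrt a,\qquad q\to-2ie^{bz},\qquad mf'\to0,\qquad Q\to2e^{bz}.
\end{equation}

\subsection{A uniform coercivity estimate}
The term with $(P\chi)'$ in \eqref{B-two} is not controlled by the viscous term as $z\to\infty$. For this reason we use the multiplier $w=1+if$, which becomes real there. We also regularize the form temporarily. For $0<\epsilon\le1/m$, let
\begin{gather*}
\cB_\epsilon(\phi,\chi)=\cB(\phi,\chi)+\epsilon(\phi'',\chi''),\qquad D(\phi)=m^{-2}\|e^{-bz/2}L\phi\|,\\
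\cN(\phi)^2=\|\phi\|_{H^1}^2+\|Q^{1/2}\phi\|^2+D(\phi)^2+\epsilon\|\phi''\|^2.
\end{gather*}
Observe that $e^{-bz/2}L\phi=((\partial_z+1)^2-m^2)(e^{-bz/2}\phi)$, and that $|(ik+1)^2-m^2|\ge(k^2+m^2)/4$ for real $k$. By Plancherel's theorem,
\begin{equation}\label{D}
\sum_{j=0}^2m^{-j}\|e^{-bz/2}\partial_z^j\phi\|\le ND(\phi),\qquad\phi\in X.
\end{equation}
So for fixed $m$ and $\epsilon$, $\cN$ is an equivalent norm on $X$, and $\cB_\epsilon$ is bounded on $X$.

\begin{lemma}\label{Garding}
There are a compact interval $J$ and $M>0$, depending only on $a$, such that for all large $m$, all $E\in\bD$ and all $\epsilon\in(0,1/m]$,
\[
\Re\cB_\epsilon(\phi,\bar w\phi)\ge c\,\cN(\phi)^2-M\|\phi\|_{L^2(J)}^2,\qquad\phi\in X.
\]
\end{lemma}

\begin{proof}
Take $\chi=\bar w\phi$ in \eqref{B-two}, so that $P\chi=\bar wP\phi+\bar w'\phi$. We go through the terms in turn.

For large $m$ we have $\Re(w\vartheta)=\Re\mu-f\Im\mu+fs\ge\sqrt a/2$. Also $m|f'|\le4fs\le4m^{-1/2}Q^{1/2}$, because $fs\le m$. Since $|\vartheta w'|\le Nm|f'|$, we get
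\[
\Re\big[(\vartheta P\phi,P\chi)-im(f'\phi,P\chi)\big]
\ge\frac{\sqrt a}2\|P\phi\|^2-Nm^{-1/2}\|Q^{1/2}\phi\|\,\|\phi\|_{H^1}.
\]

Next, \eqref{q} gives
\[
\Re(wq)\ge m^2\Big(fs+\frac{\sqrt a\,s^2}{a+s^2}\Big)-Nm\min\{s,1\}.
\]
If $h\le1/2$, then $fs\ge s/2$. If $h>1/2$, then $s\ge1$. In both cases the bracket is at least $c(fs+\min\{s,1\})$. So $\Re(wq)\ge cQ$ for large $m$.

For the viscous term, we have $L\chi=\bar wL\phi+2\bar w'P\phi+\bar w''\phi$ and $\Re w=1$. By \eqref{D},
\[
m^{-4}\Re(e^{-bz}L\phi,L\chi)\ge(1-Nm^{-1})D(\phi)^2.
\]

Since $\Re(P\phi,(P\phi)')=0$, estimates \eqref{f-z} and \eqref{D} yield
\[
A^{-1}\big|\Re\big(P\phi,(P\chi)'\big)\big|
\le NA^{-1}\big(\|f(P\phi)'\|\,\|\phi\|_{H^1}+\|\phi\|_{H^1}^2\big)\le Nm^{-7/2}\cN(\phi)^2.
\]
Finally, $\epsilon\Re(\phi'',\chi'')\ge\frac\epsilon2\|\phi''\|^2-Nm^{-1}\|\phi\|_{H^1}^2$.

Adding these estimates and \eqref{R}, we find for large $m$ that
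\[
\Re\cB_\epsilon(\phi,\bar w\phi)\ge c\,\cN(\phi)^2-N\|\phi\|^2.
\]
By \eqref{D}, $\cN(\phi)^2\ge c\int(Q+e^{-bz})|\phi|^2dz$. For $z\ge z_1$ we have $Q(z)\ge m^2\min\{s(z_1),1\}$, and the right side tends to $e^{bz_1}$ as $m\to\infty$. Thus, if $J=[-z_1,z_1]$ with $z_1$ large, the part of $N\|\phi\|^2$ outside $J$ can be absorbed for all large $m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{instability}]
Multiplication by $\bar w$ is an automorphism of $X$. By Lemma \ref{Garding} and the Lax--Milgram theorem, for each $\psi\in L^2(J)$ there is a unique $\phi\in X$ with
\begin{equation}\label{resolvent}
\cB_\epsilon(\phi,\chi)+M\int_J\phi\bar\chi\,dz=\int_J\psi\bar\chi\,dz\qquad\text{for all }\chi\in X,
\end{equation}
and $\cN(\phi)\le N\|\psi\|$. Set $\cK_{m,\epsilon}(E)\psi=\phi|_J$. This is a compact operator on $L^2(J)$ that depends holomorphically on $E$.

After enlarging $J$ and $M$, we may define $\cK_\infty(E)$ in the same way from the form $\mathfrak h(\phi,\chi)-E(\phi,\chi)$ on $X_\infty$, using the multiplier $1+i$. The operator $1-M\cK_\infty(E)$ fails to be invertible precisely when $E$ is an eigenvalue of $H$.

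We claim that
\begin{equation}\label{norm-conv}
\sup_{E\in\bD,\ 0<\epsilon\le1/m}\|\cK_{m,\epsilon}(E)-\cK_\infty(E)\|\to0\qquad\text{as }m\to\infty.
\end{equation}
Along any sequence $m\to\infty$, let $E_m\to E$, $\epsilon_m\le1/m$ and $\psi_m\rightharpoonup\psi$, and let $\phi_m$ solve \eqref{resolvent}. A subsequence of $\phi_m$ converges to some $\phi$, weakly in $H^1$ and locally uniformly. By \eqref{coef-conv}, \eqref{D} and Fatou's lemma, $\phi\in X_\infty$.

For $\chi\in C_0^\infty(\R)$, integration by parts gives $\epsilon_m(\phi_m'',\chi'')\to0$ and
\[
m^{-4}(e^{-bz}L\phi_m,L\chi)=\big(\phi_m,\,m^{-4}L^*(e^{-bz}L\chi)\big)\to(e^{-bz}\phi,\chi).
\]
With \eqref{B-two}, \eqref{R} and \eqref{coef-conv}, we conclude that $\cB_{\epsilon_m}(\phi_m,\chi)\to\mathfrak h(\phi,\chi)-E(\phi,\chi)$. Since $C_0^\infty(\R)$ is dense in $X_\infty$, it follows that $\cK_{m,\epsilon_m}(E_m)\psi_m\to\cK_\infty(E)\psi$ strongly. By compactness, $\cK_\infty(E_m)\psi_m$ has the same limit. This proves \eqref{norm-conv}.

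For large $m$, the inverse of $1-M\cK_{m,\epsilon}(E)$ therefore exists on $\partial\bD$, with a bound independent of $m$ and $\epsilon$. If it existed on all of $\bD$, the maximum principle would give the same bound at $E_0$. For large $m$ this contradicts \eqref{norm-conv}, because $1-M\cK_\infty(E_0)$ has a kernel. By the Fredholm alternative, for every large $m$ and every $\epsilon\in(0,1/m]$ there are thus $E_\epsilon\in\bD$ and $\phi_\epsilon\in X$ with
\[
\cB_\epsilon(\phi_\epsilon,\cdot)=0\ \text{ at }E=E_\epsilon,\qquad \|\phi_\epsilon\|_{L^2(J)}=1,\qquad \cN(\phi_\epsilon)\le N.
\]

Now fix $m$ and let $\epsilon\to0$. Along a subsequence, $E_\epsilon\to E$, $\phi_\epsilon\rightharpoonup\phi$ in $H^1$, and $e^{-bz/2}\phi_\epsilon$ converges weakly in $H^2$. We have $\|\phi\|_{L^2(J)}=1$ and $\epsilon(\phi_\epsilon'',\chi'')=O(\sqrt\epsilon)$ for $\chi\in X$. So $\phi$ satisfies the assumptions of Lemma \ref{reduction}. Finally, $\Re\lambda\ge A\sqrt a/2-1$, which exceeds $K$ if $m$ is large.
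\end{proof}

\section{Approximation estimates and proof of Theorem \ref{main}}\label{sec-proof}
We now fix
\[
\sigma=\frac{1+a}4\in\Big(\frac a2,\frac12\Big),\qquad K=1+\frac{1-\sigma}{1-2\sigma}>2,
\]
and take $A=A(a,K)$ from Proposition \ref{instability}. This determines the data \eqref{data}. The constants in this section depend only on $a$, $\Omega$ and the choices already made.

\subsection{Comparison with the linearized problem}
Let $Z$ be the state of a strong solution. By \eqref{U-bound} and \eqref{G-def},
\begin{equation}\label{G-bound}
\|\sqrt\rho\,G\|\le Nt^{-1}\|Z\|+2\|F\|.
\end{equation}
Insert this in \eqref{I3}, add \eqref{I4} with the weight $t^{-2}$, and recall that $F$ vanishes to infinite order at $t=0$. We obtain $K_1\ge K+1$ and $T_0\in(0,1/4]$ such that, for $t\le T_0$, we have $2\|F(t)\|\le t^{K_1}$ and
\begin{equation}\label{diff-ineq}
\frac12\frac d{dt}\|Z\|^2+\|\nabla v\|^2\le\frac{K_1}t\|Z\|^2+t^{K_1}\|Z\|.
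\end{equation}
Consequently,
\begin{equation}\label{growth}
t^{-K_1}\|Z(t)\|\le\tau^{-K_1}\|Z(\tau)\|+t,\qquad \tau\le t\le T_0.
\end{equation}

\begin{proposition}\label{approx}
For every $\Lambda>1$ there is $T_1\in(0,T_0/\Lambda]$ with the following property. If $\tau\le T_1$, and a strong solution on $[\tau,\Lambda\tau]$ satisfies $\tau^{K_1}\le\|Z(\tau)\|\le\tau$, then
\[
\|Z(\Lambda\tau)-S_\Lambda Z(\tau)\|\le3\|Z(\tau)\|.
\]
\end{proposition}

\begin{proof}
Suppose that the estimate fails for a sequence of solutions with $\tau=\tau_k\to0$. We suppress the index $k$ on these solutions, and put $\ell=\tau^{1/b}$ and $\epsilon=\|Z(\tau)\|$. On $\ell^{-1}\Omega\times[1,\Lambda]$ define
\begin{gather*}
\zeta_k=\ell^{-1}\zeta,\qquad \rho_k=\ell^a\rho,\qquad u_k=\tau\ell^{-1}u,\qquad
v_k=\epsilon^{-1}\tau^{1/2}v,\qquad \eta_k=\epsilon^{-1}\tau^{-1/2}\eta,\\
M_k=\tau\nabla\bar U,\qquad W_k=\tau^2\Gamma(\zeta/\bar r)\bar W,\qquad e_k=\nabla\bar r,\qquad F_k=\epsilon^{-1}\tau^{3/2}F/\rho,
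\end{gather*}
where all right sides are evaluated at $(\ell x,\tau t)$. These functions satisfy \eqref{I1}--\eqref{I4}, and their state is $Z_k(t)=Z(\tau t)/\epsilon$. Thus $\|Z_k(1)\|=1$, and we may assume that $Z_k(1)\rightharpoonup Z_\infty$.

We check the remaining hypotheses of Lemma \ref{compact}. Since $\epsilon\ge\tau^{K_1}$, we have $\|\sqrt{\rho_k}F_k\|\le\Lambda^{K_1}\tau\to0$, and \eqref{growth} bounds $\|Z_k(t)\|$ uniformly. The decay of $M_k$ and $W_k$ follows from \eqref{U-bound}. On a fixed disc $B_R$ and for large $k$, we have $M_k=\nabla U$, $e_k=e_r$, $W_k=\Gamma(\zeta_k/|x|)W$, and
\[
u_k=U+\delta_kv_k,\qquad \zeta_k=|x|-\delta_k\eta_k,\qquad \delta_k=\epsilon\tau^{1/2-1/b}\le\tau^{1/2}\to0.
\]
In particular, $\int_{B_R}\zeta_k^{-a}(\zeta_k-|x|)^2dx\to0$ uniformly in $t$. Because $a<1$, for every $\nu>0$ we have
\[
|s-r|\le\nu+N(\nu,R)\,s^{-a}(s-r)^2,\qquad s>0,\quad 0\le r\le R.
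\]
Hence $\zeta_k\to|x|$ in $L^1(B_R)$, uniformly in $t$. It follows that $\rho_k^{-1}=\zeta_k^a\to\beta^{-1}$ in $L^1(B_R)$, and that $W_k\to aW$ in measure. Inequality \eqref{tail} is invariant under the rescaling, so \eqref{zeta-rho} gives $\rho_k\to\beta$ in $L^2(B_R)$. Finally, $\sqrt{\rho_k}u_k\to\sqrt\beta U$ in $L^2(B_R)$. All these limits are uniform in $t$.

We have $\|Z_k(1)-Z_\infty\|^2\to1-\|Z_\infty\|^2\le1$. Lemma \ref{compact} and Corollary \ref{quasi} now give
\[
\limsup_{k\to\infty}\|Z_k(\Lambda)-S_\Lambda Z_k(1)\|\le\sqrt2+\sqrt2<3,
\]
a contradiction.
\end{proof}

Let $R_*>2^K$ be the spectral radius of $S_2$. By Corollary \ref{quasi}, the spectrum on the circle of radius $R_*$ is a finite set of isolated eigenvalues. It is symmetric under conjugation, so its Riesz projection $\Pi\ne0$ acts on the real space $\bL$. The range of $\Pi$ lies in $\bL_0$. Define the cone
\[
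\cC=\{Y\in\bL:\ \|Y\|\le2\|\Pi Y\|\}.
\]

\begin{corollary}\label{cone}
There is $\Lambda\ge2$ such that, under the assumptions of Proposition \ref{approx}, $Z(\tau)\in\cC$ implies
\[
Z(\Lambda\tau)\in\cC\qquad\text{and}\qquad\|Z(\Lambda\tau)\|>\Lambda^K\|Z(\tau)\|.
\]
\end{corollary}

\begin{proof}
Choose $R_1<R_*$ larger than $2^K$ and than the spectral radius of $S_2(1-\Pi)$. Put $\Lambda=2^j$ and $\Theta=R_1^j$. For large $j$, the spectral radius formula gives
\[
\|S_\Lambda\Pi Y\|\ge\Theta\|\Pi Y\|\quad(Y\in\bL),\qquad
\|S_\Lambda(1-\Pi)\|+3\le\frac\Theta{6\|\Pi\|},\qquad \Theta>3\Lambda^K.
\]
Let $Y=S_\Lambda\Pi Z(\tau)$. Then $\Pi Y=Y$ and $\|Y\|\ge\frac\Theta2\|Z(\tau)\|$. By Proposition \ref{approx},
\[
\|Z(\Lambda\tau)-Y\|\le\frac{\Theta\|Z(\tau)\|}{6\|\Pi\|}\le\frac{\|Y\|}{3\|\Pi\|}.
\]
Since $\|\Pi\|\ge1$, we get $\|\Pi Z(\Lambda\tau)\|\ge\frac23\|Y\|$ and $\frac23\|Y\|\le\|Z(\Lambda\tau)\|\le\frac43\|Y\|$. Both assertions follow.
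\end{proof}

\subsection{Construction of strong solutions}
Fix $\Lambda$ from Corollary \ref{cone} and the corresponding $T_1$. By Lemma \ref{lin-wp}, there are a divergence-free $\varphi_*\in C_0^\infty(\R^2)$ and $\psi_*\in C_0^\infty(\R^2\setminus\{0\})$ such that $Z_*=\sqrt\beta(\varphi_*,\psi_*)$ satisfies $\|Z_*\|=1$ and $\|\Pi Z_*\|>1/2$.

Let $T\le T_1$ and $\tau_j=\Lambda^{-j}T$. At time $\tau=\tau_k$ we prescribe
\begin{equation}\label{start}
v(x,\tau)=\delta\tau^{-1/2}\varphi_*(\tau^{-1/b}x),\qquad
\eta(x,\tau)=\delta\tau^{1/2}\psi_*(\tau^{-1/b}x),\qquad 0\le\delta\le2\tau^K.
\end{equation}
For large $k$ these functions are supported in $B_{1/2}$, and $\|\eta/\bar r\|_{L^\infty}\le N\tau^{K+1/2-1/b}\to0$. Hence $Z(\tau_k)/\delta\to Z_*$ as $k\to\infty$, uniformly in $\delta>0$. For all large $k$ we therefore have
\begin{equation}\label{start-cone}
\bar r/2\le\zeta(\cdot,\tau_k)\le2\bar r,\qquad Z(\tau_k)\in\cC,\qquad \|Z(\tau_k)\|\ge3\delta/4.
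\end{equation}

\begin{lemma}\label{shooting}
If $T$ is small enough, the following holds for every $\alpha\in[1/2,1]$ and all large $k$. There are $\delta\in[0,2\tau_k^K]$ and a strong solution on $[\tau_k,T]$ with data \eqref{start} such that
\begin{equation}\label{max}
\max_{0\le j\le k}\tau_j^{-K}\|Z(\tau_j)\|=\alpha
\end{equation}
and, with $N$ independent of $k$,
\begin{equation}\label{uniform}
\|Z(t)\|\le Nt^K,\qquad \|v(t)\|_{H^1}\le1,\qquad \int_{\tau_k}^T\|\sqrt\rho\,v_t\|^2dt\le1.
\end{equation}
\end{lemma}

\begin{proof}
Let $\cA$ be the identity plus the Stokes operator on $\Omega$, and write $|w|_s=\|\cA^{s/2}w\|$. By $H^2$ regularity and interpolation, $\|w\|_{H^s}\le N|w|_s$ for $0\le s\le2$. Let $\cV_n$ be the span of the first $n$ eigenfunctions of $\cA$.

\emph{Step 1: Galerkin solutions.}
We look for $v\in C^1([\tau_k,T],\cV_n)$ satisfying \eqref{v-eqn} for all $w\in\cV_n$. The function $\zeta$ is transported by the flow $\mathcal X$ of $\bar U+v$. The data are \eqref{start}, with the velocity projected onto $\cV_n$.

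After the substitution $x\mapsto\mathcal X(x,t)$, each integral involving $\rho$ in \eqref{v-eqn} has the form $\int\rho(x,\tau_k)\Phi(\mathcal X(x,t),t)\,dx$, with $\Phi$ Lipschitz in its first argument. The mass matrix is bounded below, since $\rho\ge1/2$. Picard iteration for $(v,\mathcal X)$ gives a unique local solution that depends continuously on $\delta$. It satisfies \eqref{I3} and \eqref{I4}, hence \eqref{diff-ineq} and \eqref{growth}. So it exists on all of $[\tau_k,T]$.

The left side of \eqref{max} is a continuous function of $\delta$. At $\delta=0$ it is at most $T^2<1/2$, by \eqref{growth}. At $\delta=2\tau_k^K$ it exceeds $1$ for large $n$, by \eqref{start-cone}. Choose $\delta=\delta_n$ so that \eqref{max} holds. Then \eqref{growth} and \eqref{diff-ineq} give
\begin{equation}\label{dyadic}
\|Z(t)\|\le Nt^K,\qquad \int_{\tau_j}^{\tau_{j-1}}\|\nabla v\|^2dt\le N\tau_j^{2K}\quad(1\le j\le k),
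\end{equation}
with $N$ independent of $n$, $k$ and $T$.

\emph{Step 2: an $H^1$ estimate.}
Let $\tilde G=u\cdot\nabla v+G$. Since $\rho$ is bounded in $L^{1/\sigma}$ and $H^\sigma\subset L^{2/(1-\sigma)}$, we have $\|\sqrt\rho\,w\|\le N|w|_\sigma$. Testing \eqref{v-eqn} with $v_t$ and with $\cA^{1-\sigma}v$, we obtain
\begin{equation}\label{two-tests}
\frac d{dt}\|\nabla v\|^2+\|\sqrt\rho\,v_t\|^2\le\|\sqrt\rho\,\tilde G\|^2,\qquad
|v|_{2-\sigma}\le N\big(\|v\|+\|\sqrt\rho\,v_t\|+\|\sqrt\rho\,\tilde G\|\big).
\end{equation}

Suppose that $\|v(t)\|_{H^1}\le1$. Since $\rho$ is bounded in $L^p$ for some $p>1/\sigma$, estimate \eqref{U-bound} and the Sobolev inequality give $\|\sqrt\rho\,u\|_{L^{2/\sigma}}\le N/t$. Let $\gamma=\sigma/(1-\sigma)<1$, so that $1/(1-\gamma)=K-1$. By H\"older's inequality, interpolation and Young's inequality,
\[
\|\sqrt\rho\,u\cdot\nabla v\|\le\frac Nt|v|_{1+\sigma}\le\frac Nt|v|_1^{1-\gamma}|v|_{2-\sigma}^\gamma
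\le\nu|v|_{2-\sigma}+N(\nu)\,t^{1-K}|v|_1
\]
for every $\nu>0$. Choose $\nu$ small, and use \eqref{G-bound} and the second estimate in \eqref{two-tests}. This gives
\[
\|\sqrt\rho\,\tilde G\|\le\tfrac12\|\sqrt\rho\,v_t\|+Nt^{1-K}(\|\nabla v\|+\|Z\|)+Nt^{K_1}.
\]
Hence, as long as $\|v\|_{H^1}\le1$,
\[
\frac d{dt}\|\nabla v\|^2+\frac12\|\sqrt\rho\,v_t\|^2\le Nt^{2-2K}\big(\|\nabla v\|^2+\|Z\|^2\big)+Nt^{2K_1}.
\]
Initially, $\|v(\tau_k)\|_{H^1}\le N\tau_k^{K-1/2}$. Integrating and using \eqref{dyadic}, we find
\[
\|v(t)\|_{H^1}^2+\int_{\tau_k}^t\|\sqrt\rho\,v_t\|^2dt'\le N\sum_{j\ge0}\tau_j^2\le NT^2.
\]
We fix $T$ so that $NT^2\le1/2$. By continuity, \eqref{uniform} then holds on $[\tau_k,T]$.

\emph{Step 3: the limit $n\to\infty$.}
By \eqref{uniform} and the Arzel\`a--Ascoli theorem, along a subsequence $\delta_n\to\delta$ and $v_n\to v$ in $C([\tau_k,T],L^l)$ for all $l<\infty$. Moreover, $\nabla v_n$ and $\partial_tv_n$ converge weakly in $L^2$. By the stability theorem for the transport equation and \eqref{zeta-rho}, $\zeta_n\to\zeta$ in $C([\tau_k,T],L^1)$ and $\rho_n\to\rho$ in $C([\tau_k,T],L^p)$ for all $p<2/a$. Since we may take $p>2$, every term in \eqref{v-eqn} passes to the limit. The states converge in $\bL$, uniformly in time. So the limit is a strong solution satisfying \eqref{max} and \eqref{uniform}.
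\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $T$ as in Lemma \ref{shooting} and $\alpha\in[1/2,1]$. For large $k$, consider the solution given by that lemma. We claim that
\begin{equation}\label{final}
\|Z(T)\|=\alpha T^K.
\end{equation}
Let the maximum in \eqref{max} be attained at the index $j_0$. For $j_0\le j\le k$, estimate \eqref{growth} gives
\[
\tau_j^{-K_1}\|Z(\tau_j)\|\ge\alpha\tau_{j_0}^{K-K_1}-T\ge\frac1{2T}-T\ge1.
\]
Also $\|Z(\tau_j)\|\le\tau_j^K\le\tau_j$. Starting from \eqref{start-cone} and applying Corollary \ref{cone} repeatedly, we get $Z(\tau_{j_0})\in\cC$. If $j_0\ge1$, one more application gives $\tau_{j_0-1}^{-K}\|Z(\tau_{j_0-1})\|>\alpha$, contrary to \eqref{max}. So $j_0=0$, and \eqref{final} holds.

Next we let $k\to\infty$. Denote the solutions by $(\zeta_k,v_k)$, and set $u_k=\bar U+v_k$. For $t<\tau_k$, put $u_k=0$ and $\zeta_k=\zeta_k(\cdot,\tau_k)$. Then $\zeta_k$ solves the transport equation on $[0,T]$, with data converging uniformly to $\bar r$. By \eqref{U-bound},
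\[
|\bar U|\le N|x|^{a-1},\qquad \int_0^T\!\!\int|\nabla\bar U|^2dxdt\le N\int_{B_1}|x|^{-b}dx<\infty.
\]
By \eqref{uniform}, $u_k$ is therefore bounded in $L^2((0,T),\cV)$. Along a subsequence, $v_k\to v$ in $C([\tau,T],L^l)$ for all $\tau>0$ and $l<\infty$, and $u_k\to u=\bar U+v$ in $L^2(\Omega\times(0,T))$. Hence $\zeta_k\to\zeta$ in $C([0,T],L^1)$, where $\zeta$ is transported by $u$ and $\zeta(\cdot,0)=\bar r$. The density $\rho=\zeta^{-a}$ is equimeasurable with $\rho_0$ at each time, and it lies in $C([0,T],L^p)$ for $p<2/a$.

As in Step 3 above, $(\zeta,v)$ is a strong solution on each $[\tau,T]$, and \eqref{uniform} and \eqref{final} persist in the limit. It remains to examine the initial time. We have
\[
|\sqrt\rho-\sqrt{\rho_0}|=\sqrt\rho\,\big|1-(\zeta/\bar r)^{a/2}\big|\le\sqrt\rho\,|\eta|/\bar r
\qquad\text{and}\qquad|\bar U|\le N\bar r/t.
\]
Therefore
\[
\|\sqrt\rho\,u(t)-\sqrt{\rho_0}\,\bar U(t)\|\le N\|Z(t)\|\le Nt^K.
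\]
Since $\rho_0|\bar U|^2\le N|x|^{a-2}$ is integrable, $\sqrt{\rho_0}\,\bar U(t)\to\sqrt{\rho_0}\,u_0$ in $L^2$ as $t\to0$. Thus $\sqrt\rho\,u\in C([0,T],L^2)$, with initial value $\sqrt{\rho_0}\,u_0$. Applying Lemma \ref{identities} on $[\tau,T]$ and letting $\tau\to0$, we obtain the weak formulation of \eqref{INS} and the energy equality \eqref{energy}.

So $(\rho^\alpha,u^\alpha)=(\rho,u)$ is a Leray--Hopf solution with the properties in (iii). The number $\|Z(T)\|$ is determined by $(\rho,u)(\cdot,T)$. By \eqref{final}, different values of $\alpha$ give different solutions.
\end{proof}

\section{Densities in Lebesgue spaces}\label{sec-end}

\begin{proof}[Proof of Corollary \ref{cor}]
Choose $a\in(s,2/p)$, and apply Theorem \ref{main} with a disc of radius $R$. Near $x_0$, the velocity $u_0$ is homogeneous of degree $a-1$, so it belongs to $H^s$. By construction, $\rho_0(x)=\bar r(2(x-x_0)/R)^{-a}$. Hence $\|\rho_0-1\|_{L^p}^p=NR^2$, which is less than $\epsilon^p$ for small $R$.

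On $\T^n$, extend the solutions on $\T^2$ so that they do not depend on $x_3,\dots,x_n$, and set the additional velocity components equal to zero. Averaging a test field over these variables reduces the weak formulation to the planar one.
\end{proof}

\begin{remark}
\textup{(a)} By \cite[Remark 6.1]{FP}, the weighted mean oscillation of $|x|^{-a}$ is $O(a)$. So non-uniqueness already occurs at singularities that satisfy the smallness condition of the linear theory in \cite{FP}. The amplitude $A$ of the vortex is large and depends on $a$.

\textup{(b)} Our density depends on $p$. We do not decide whether uniqueness can fail for a single density that lies in $L^p$ for all finite $p$.
\end{remark}

\end{document}
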